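\documentclass[oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ob}{\overline{\mathcal{O}}}
\newcommand{\Cb}{\mathbf{C}}
\newcommand{\Tb}{\mathbf{T}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\pb}{\overline{\mathfrak{p}}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\eo}{e_{\mathrm{ord}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\HH}{H}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
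\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Anticyclotomic Selmer ranks for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an analogue of Mazur's anticyclotomic rank conjecture for Galois representations attached to definite unitary groups in $2n$ variables. At a generic non-ordinary split prime $p$, under image and parity hypotheses, all but finitely many twists by finite-order characters of the anticyclotomic $\ZZ_p$-extension have Selmer rank zero or one. We do not assume the non-vanishing of any cycle or $L$-value.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Mazur conjectured that the rank of an elliptic curve over $\QQ$ grows along the anticyclotomic $\ZZ_p$-extension of an imaginary quadratic field $E$ only as fast as root numbers force it to. The known proofs have two halves. Euler system arguments \cite{Ko,BD} bound the $\chi$-part of the Selmer group once a Heegner point or a toric period is known to be non-zero. The theorems of Cornut \cite{Cor} and Vatsal \cite{Va} then supply this non-vanishing for almost all $\chi$.

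For conjugate self-dual representations of $\GL_{2n}/E$, the first half is now well developed. Graham and Shah \cite{GS} construct an anticyclotomic Euler system from cycles on Shimura varieties for $\U(1,2n-1)$, with the aim of showing that Selmer groups have rank one. Related constructions and bounds appear in \cite{Di,LTXZZ,CZ}. The resulting bounds all assume that some class or period is non-zero, and we know of no analogue of the second half for general $n$. In this paper we prove the expected rank formula directly, for every $n$, at primes which are sufficiently far from ordinary.

Let $W$ be a positive definite Hermitian space over $E$ of dimension $2n$. Let $\pi$ be an automorphic representation of $H=\U(W)$ whose base change to $\GL_{2n}/E$ is cuspidal. Let $p>2n+2$ be a prime which splits in $E$ and at which $\pi$ is unramified. We write $V$ for the associated $p$-adic representation of $G_E$, normalised so that $V^c\cong V^*(1)$. Let $h$ be the number of positive Hodge--Tate weights of $V$ at one prime above $p$; at the other prime there are $2n-h$. For trivial weight, $h=n$. We consider the following conditions:
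\begin{itemize}
\item[(Im)] In some basis of a Galois stable lattice $T\subset V$, the image of $G_E$ contains $\Sp_{2n}(\ZZ_p)$.
\item[(Par)] $\dim \HH^1_f(E,V)\equiv h \pmod 2$.
\item[(Mon)] The Zariski closure of the image of an inertia group above $p$ contains $\SL(V)$.
\end{itemize}
Let $\Gamma$ be the Galois group of the anticyclotomic $\ZZ_p$-extension $\bigcup_r E_r$ of $E$. Our main result is the following.

\begin{theoremx}\label{A}
Suppose that \textup{(Im)}, \textup{(Par)} and \textup{(Mon)} hold. Then, for all but finitely many finite-order characters $\chi$ of $\Gamma$,
\[
\dim \HH^1_f(E,V\otimes\chi)=\begin{cases}1&\text{if $h$ is odd,}\\ 0&\text{if $h$ is even.}\end{cases}
\]
\end{theoremx}

\begin{corollary*}
Under the same conditions, $\dim\HH^1_f(E_r,V)=p^r+O(1)$ if $h$ is odd, and $\dim\HH^1_f(E_r,V)$ is bounded if $h$ is even.
\end{corollary*}

The global input does not use (Mon), so it also applies to ordinary and to self-dual representations. It includes the weak Leopoldt conjecture over the anticyclotomic tower. Let $S$ be a finite set of primes containing $p$ and the ramified primes, and let $G_S$ be the corresponding quotient of $G_E$.

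\begin{theoremx}\label{B}
Suppose that \textup{(Im)} and \textup{(Par)} hold. Then, for all but finitely many continuous characters $\kappa\colon\Gamma\to\overline{\QQ}_p^\times$, we have $\HH^2(G_S,V\otimes\kappa)=0$, and
\[
\HH^1(G_S,V\otimes\kappa)\longrightarrow \HH^1(E_v,V\otimes\kappa)
\]
is an isomorphism for each $v\mid p$. In particular, $\dim\HH^1_f(E,V\otimes\chi)\le\min(h,2n-h)$ for all but finitely many $\chi$ of finite order.
\end{theoremx}

\begin{remark}
Condition (Par) plays the role of the Heegner hypothesis: for a modular form it says that the Selmer rank over $E$ is odd. The parity conjecture would make it a condition on the root number, but we do not prove that conjecture. The rank of $\HH^1_f(E,V)$ itself may be arbitrarily large. There is no condition on the weight of $\pi$ or on its ramification away from $p$.
\end{remark}

\begin{remark}
Condition (Mon) can be checked on Satake parameters. Suppose that the crystalline Frobenius eigenvalues are multiplicatively independent. Suppose also that no non-empty proper subset of them has valuations adding up to minus the sum of equally many Hodge--Tate weights. Then the algebraic monodromy group of the decomposition group is connected, irreducible and of maximal rank. It is therefore $\GL(V)$, and (Mon) follows.
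\end{remark}

\begin{remark}
We state the limits of these results. Condition (Mon) excludes ordinary primes and, for $n>1$, self-dual representations. Thus Theorem \ref{A} does not cover the situation of \cite{GS}, and we do not show that the classes constructed there are non-zero. We also use the endoscopic classification for generic parameters \cite{Mok,KMSW}, and inherit its dependence on the general weighted fundamental lemma.
\end{remark}

\subsection{Outline of the paper}

The proof of Theorem \ref{B} occupies \S\S\ref{s:forms}--\ref{s:primes}. We twist $\pi$ until its Hodge--Tate weights lie on one side of zero, and consider its theta lift to $\U(2n+1,1)$. The constant term is a theta lift $\vartheta$ to a definite group in $2n$ variables. We deform $\vartheta$ along characters ramified at auxiliary primes, and show by Ribet's method that its zeros produce Selmer classes. We choose the primes so that the deformation has no Selmer classes. This gives two conclusions:
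\begin{enumerate}
\item $\vartheta$ is non-zero for some character ramified at the auxiliary primes;
\item if $\vartheta$ is non-zero at the trivial character, then the undeformed Selmer group vanishes.
\end{enumerate}
To pass from the first to the second, we remove each auxiliary prime $\ell$ from the conductor by an $\ell$-adic congruence, at the cost of changing the infinity type.

The use of tame deformations together with a theta lift from $\U(2)$ to $\U(3,1)$ comes from the announced proof of the Selmer converse for elliptic curves \cite{OA}; see the exposition \cite{BT}. We use no result of those papers. Our argument also draws on \cite{SU,BC09} for Eisenstein congruences, on \cite{MR} for the choice of primes, and on \cite{Sw} for limits along an ultrafilter. Hecke operators controlling monodromy are constructed in greater generality by Mundy \cite{Mu}. The determinant identities in \S\ref{s:cong} are in the spirit of \cite{DKSW}.

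Theorem \ref{B} puts a non-degenerate alternating form on local Iwasawa cohomology. The Selmer group at $\chi$ is the radical of this form on the Bloch--Kato subspace. Theorem \ref{A} then follows from a purely local result, proved in \S\ref{s:local}. Let $\Lambda$ be the Iwasawa algebra of $\Gamma$.

\begin{theoremx}\label{C}
Let $V$ be a crystalline representation of $G_{\QQ_p}$ with lattice $T$ and with $h$ positive Hodge--Tate weights, where $0<h<\dim V$. Suppose that $\bigwedge^hV$ is absolutely irreducible under every open subgroup of inertia. Let $G_{\QQ_p}\to\Gamma$ be a ramified homomorphism, and let $\Omega$ be a non-zero $\Lambda$-valued alternating $h$-form on $\HH^1(\QQ_p,T\otimes\Lambda)$. Then, for all but finitely many finite-order $\chi$, the specialisation of $\Omega$ is non-zero on $\bigwedge^h\HH^1_f(\QQ_p,V\otimes\chi)$.
\end{theoremx}

The idea is that the Bloch--Kato subspaces converge to the Hodge--Tate filtration, in coordinates which are defined over a discretely valued field. We construct these coordinates by a variant of Colmez's pushforward along a diffeomorphism \cite{Col}. Berger's theorem on universal norms \cite{Be05} is a related statement about single classes. Earlier rank bounds at non-ordinary primes in higher dimension, such as \cite{LP}, assume cotorsion of signed Selmer groups and conditions on logarithmic matrices.

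\subsection{Notation and conventions}
\begin{itemize}
\item We put $N=2n$. The coefficient field of $V$ is $L$, with integers $\OO$. We write $\Ob$ for the integers of $\overline{\QQ}_p$.
\item We fix $E\subset\CC$ and, for every prime $\ell$, an isomorphism $\iota_\ell\colon\CC\cong\overline{\QQ}_\ell$. We use $\iota_p$ without comment.
\item The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$. We write $V\kappa$ for $V\otimes\kappa$, and $I_v$ for inertia at $v$.
\item We fix a non-principal ultrafilter on $\mathbb{N}$, and take limits of bounded sequences along it. Let $\Cb$ be the ring of bounded sequences in $\CC_p$ modulo those tending to zero. It is a complete algebraically closed valued field containing $\CC_p$.
\item In \S\S\ref{s:forms}--\ref{s:primes}, $C$ is a constant which may change from line to line. It may depend on the number of auxiliary primes, but never on the primes themselves or on the precision $m$.
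\end{itemize}

\section{Preliminaries I: Galois representations}

\subsection{Base change} We collect the results we need from \cite{Sh,CH,Ca,Mok,KMSW}. The primes $\pp,\pb$ above $p$ are labelled once and for all so that part (2) holds.

\begin{theorem}\label{gal}
Let $\sigma$ be a cuspidal automorphic representation of the unitary group of an even-dimensional Hermitian space over $E$. Suppose that $\sigma_\infty$ is a discrete series with infinitesimal character $(a_i)$. Then $\sigma$ has a semisimple Galois representation
\[
\rho_\sigma=\bigoplus\nolimits_j\rho_j\otimes(1\oplus\epsilon\oplus\dots\oplus\epsilon^{b_j-1}),\qquad \rho_\sigma^c\cong\rho_\sigma^*(1),
\]
with one term for each factor of its Arthur parameter, such that:
\begin{enumerate}
\item At primes unramified for $E$ and $\sigma$, it is unramified (crystalline above $p$). Its Frobenius eigenvalues are those of $\phi_{\sigma_v}\otimes|\cdot|^{1/2}$, where $\phi_{\sigma_v}$ is the local parameter.
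\item Its Hodge--Tate weights are $\frac12-a_i$ at $\pp$ and $\frac12+a_i$ at $\pb$.
\item If all $b_j=1$, then $\sigma$ is tempered and has multiplicity one, and $\rho_\sigma$ is pure of weight $-1$. Moreover $\rho_\sigma$ corresponds to $\phi_{\sigma_v}\otimes|\cdot|^{1/2}$, including monodromy, at every $v\nmid p$.
\end{enumerate}
\end{theorem}

We have $V=\rho_\pi$. We call $\pi$ \emph{positive} if its infinitesimal character satisfies $a_1>\dots>a_N\ge\frac32$. In this case the Hodge--Tate weights of $V$ are $\le-1$ at $\pp$ and $\ge2$ at $\pb$.

\subsection{Characters} Let $\Tb=\U(1)$, and let $\Tb(\widehat\ZZ)$ be the maximal compact subgroup of $\Tb(\Ab_f)$. Let $e_0$ be the class number of $\Tb$, and put $e=(p-1)e_0\cdot\#\OO_E^\times$. For $t\in\Tb(\Ab)$, choose $\alpha\in\Tb(\QQ)$ with $\alpha^{-1}t_f^{e_0}\in\Tb(\widehat\ZZ)$, and set $\nu(t)=(\alpha^{-1}t^{e_0})^{e/e_0}$. This is a homomorphism trivial on $\Tb(\QQ)$.

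The component $\eta=\nu_\infty$ is an unramified character of infinity type $z^e$. For split $\ell$, the component $\nu_\ell$, valued in $\ZZ_\ell^\times$ via $\iota_\ell$, is its $\ell$-adic avatar. These characters are trivial at the non-split finite places. We view them on unitary groups through the determinant, and on $G_E$ through class field theory. The character $\nu_p$ factors through $\Gamma$, and $\pi\eta^k$ is positive for large $k$. Twisting preserves (Im), because $\Sp_N(\ZZ_p)$ is perfect.

\subsection{Selmer groups}\label{s:sel} Put
\[
\Sel(V\kappa)=\ker\big(\HH^1(G_S,V\kappa)\to\HH^1(E_\pp,V\kappa)\big).
\]
Conjugation sends a class $b$ for $V\kappa$ to a class $b^*$ for $(V\kappa)^*(1)$. Let $A(a,b)=\langle a,b^*\rangle_\pp$ be the local Tate pairing. By the sign theorem \cite{BC11}, the induction of $V\kappa$ to $G_\QQ$ is symplectic with multiplier $\epsilon$. The Tate pairing on $\HH^1(E_\pp,V\kappa)\oplus\HH^1(E_{\pb},V\kappa)$ is therefore the symmetric form $A(a,b)+A(b,a)$.

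Suppose that $\kappa$ has finite order or is a power of $\nu_p$. By purity, $V\kappa$ has no local cohomology at $v\nmid p$, and no $\HH^0$ or $\HH^2$ above $p$. By Poitou--Tate duality, the image of $\HH^1(G_S,V\kappa)$ is then maximal isotropic.

\begin{lemma}\label{parity}
If \textup{(Par)} holds, then $\dim\Sel(V\nu_p^k)$ is even for all $k\in\ZZ$. If one of these groups vanishes, then $\Sel(V\kappa)=0$ for all but finitely many $\kappa$.
\end{lemma}
\begin{proof}
For $\kappa=1$, the local conditions defining $\Sel$ and $\HH^1_f$ are maximal isotropic. Their intersection has codimension congruent to $h$ modulo $2$ in each of them. Hence the dimensions of their intersections with any maximal isotropic subspace differ by $h$ modulo $2$, and $\dim\Sel(V)$ is even.

Consider the fibre of $R\Gamma(G_S,T\otimes\Lambda)\to R\Gamma(E_\pp,T\otimes\Lambda)$. It has Euler characteristic zero, and $T$ is residually irreducible, so it is represented by a square matrix in degrees $1$ and $2$. This proves the second claim. Now invert $p$ and the finitely many primes of $\Lambda$ supporting the local cohomology away from $p$. The complex becomes skew self-dual, so the torsion of its $\HH^2$ carries a non-degenerate alternating Cassels--Tate pairing \cite[\S10.2]{Ne}. Thus $\dim\Sel(V\nu_p^k)$ is congruent to the generic rank modulo $2$, for every $k$.
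\end{proof}

\section{Preliminaries II: Holomorphic forms}\label{s:forms}

Let $W'$ be positive definite of dimension $N$, and let $W''$ be the sum of $W'$ and a hyperbolic plane. Put $H'=\U(W')$ and $G=\U(W'')$. We write $F_P$ for the constant term of a form $F$ along the stabiliser $P$ of an isotropic line in this plane.

For neat $K=K^pG(\ZZ_p)$, the Shimura variety of $G$ is a union of components of a PEL Shimura variety. Let $X_K$ be its smooth toroidal compactification over $\Ob$ \cite{La13}. The boundary is a disjoint union of abelian schemes. The Hodge bundle is $\omega^+\oplus\omega^-$, of ranks $N+1$ and $1$. For a lattice $\tau$ in an irreducible representation of $\GL_{N+1}$, put
\[
M_k=\varinjlim\nolimits_{K^p}\HH^0\big(X_K,\tau(\omega^+)\otimes(\omega^-)^k\big).
\]
Then $M_k[1/p]$ is the space of holomorphic automorphic forms of type $\tau\boxtimes z^{-k}$ for $\U(N+1)\times\U(1)$.

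Let $J\subset G(\ZZ_p)$ be the parahoric subgroup of type $(1,N+1)$ defined by the canonical subgroup. Forms of level $J$ restrict to the ordinary locus, and we write $\|\cdot\|$ for the supremum norm there. We use the following standard facts; see \cite[Ch.~8]{Hi}.
\begin{itemize}
\item The group $G(\Ab_f^p)$ acts by isometries.
\item Let $U=p^{k-N-1}[J\operatorname{diag}(p,1,\dots,1)J]$ be the normalised trace of Frobenius. It has norm $\le1$, and we put $\eo=\lim U^{j!}$. On an unramified representation, its eigenvalues have the form $p^{k-(N+1)/2}\beta$, with $\beta$ a Satake parameter at a prime above $p$.
\item Let $\mathrm{Ha}$ be the Hasse invariant, a section of $(\omega^-)^{p-1}$ modulo $p$. If $(p-1)p^j\mid w$, then $\mathrm{Ha}^{w/(p-1)}$ is defined modulo $p^j$. On the ordinary locus it is invertible and commutes with $G(\Ab_f^p)$ and $U$.
\item Fix a CM point $z_0$ of the ball which is fixed by $H'(\RR)$. For a suitable $g_p\in G(\ZZ_p)$, the points $[z_0,g_pg^p]$ lie in the ordinary locus at level $J$. Hence $|F(g_pg^p)|\le |p|^{-C}\|F\|$ for all $g^p\in G(\Ab_f^p)$ and all $F$ of a fixed weight.
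\end{itemize}

\begin{lemma}\label{lift}
Fix $k$ and a neat level $K_0$. There are finitely many $g_i\in G(\Ab_f^p)$ with the following property. Let $F\in M_k$ have level $K\subset K_0$, and suppose that $F_P(g_iu)\in p^{j+C}\tau$ for all $i$ and all $u\in K_0^p$. Then, for all large $w$ divisible by $(p-1)p^j$, some cusp form in $M_{k+w}$ of level $K$ is congruent to $\mathrm{Ha}^{w/(p-1)}F$ modulo $p^j$.
\end{lemma}
\begin{proof}
Let the $g_i$ represent the cusps of level $K_0$. We may take them trivial at $p$, by the Iwasawa decomposition and weak approximation for $P$. In characteristic zero, the restriction of $F$ to the boundary component of $g_iu$ is determined by $F_P(g_iu)$. After translation by $u$, it is pulled back from the $i$-th component at level $K_0$. The integral sections on that fixed component form a lattice in a subspace of $\tau[1/p]$. So, for suitable $C$, the form $F$ vanishes modulo $p^j$ on the boundary.

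The higher direct images of the cuspidal subsheaf on the minimal compactification vanish \cite[Theorem 3.9]{La16}. The bundle $\omega^-$ is ample there, because $\det\omega^+\otimes(\omega^-)^{-1}$ is torsion. By Serre vanishing, cusp forms modulo $p^j$ of weight $k+w$ lift when $w$ is large.
\end{proof}

\section{Theta lifts}\label{s:theta}

Until \S\ref{s:proofB} we assume that $\pi$ is positive. Put $\lambda_i=a_i-(N+\frac12-i)\ge1$, and let $\tau$ have highest weight $(\lambda_1+n,\dots,\lambda_N+n,n)$.

\subsection{The correspondence} We use Weil representations with trivial splitting characters. At a split prime, the model for a space of dimension $k$ consists of Schwartz functions on $M_{N\times k}(\QQ_\ell)$, with the action $\Phi(h^{-1}Xg)|\det h|^{-k/2}|\det g|^{n}$. The \emph{standard} vector is the characteristic function of the integral matrices. We write $\theta(f,\Phi)(g)=\int_{[H]}f(h)\theta_\Phi(g,h)\,dh$.

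At infinity we use polynomials in the Fock variables attached to the positive part of the space, and call these vectors \emph{holomorphic}. By \cite{KV}, for a suitable additive character they lift $\pi_\infty$ to itself on $\U(N)$, and to holomorphic forms of weight $(\tau,n)$ on $\U(N+1,1)$.

For each finite $v$, exactly one Hermitian space of dimension $N$ carries a non-zero local lift $\pi'_v$ of $\pi_v$, and $\pi_v'$ has the same parameter as $\pi_v$ \cite{SZ,GI}. At a split place, the lift of $\pi_v\psi_v$ for a unitary character $\psi_v$ is realised by the Godement--Jacquet integral
\begin{equation}\label{GJ}
f\otimes\Phi\longmapsto\int_{\GL_N(\QQ_v)}\Phi(h^{-1})|\det h|^{-n}\psi_v(\det h)\,\pi_v(h)f\,dh .
\end{equation}
Fix an inert prime $v_0$ at which $W$ and $\pi$ are unramified. Choose the positive definite space $W'$ to be the distinguished one at every finite $v\ne v_0$. This choice is unaffected by the twists we consider.

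\begin{proposition}\label{thetafacts}
The lift $\Theta(\pi)$ to $G$ is non-zero and irreducible. For finite $v\neq v_0$, its component $\Theta_v$ is the unique irreducible subrepresentation of $|\cdot|^{-1/2}\rtimes\pi'_v$. The constant term of $\theta(f,\Phi)$ at $g$ is the value at $1$ of the lift $\theta(f,(g\Phi)_P)$ to $H'$, where $\Phi\mapsto\Phi_P$ is a product of local maps. At a split prime, $\Phi_P(X)=\int\Phi(X,u,0)\,du$.
\end{proposition}
\begin{proof}
The local description is in \cite{AG,Mi}, and the constant term formula is the tower property \cite{Ra}. The local lift at $v_0$ is non-zero by the conservation relation \cite{SZ}, since a tempered unramified representation has no lift to dimension $N-2$. We are in Weil's convergent range, so the lift is square-integrable. It is non-zero by the Rallis inner product formula \cite{GQT}, whose $L$-value is the convergent Euler product $L(\pi,\frac32)$. Howe duality gives irreducibility.
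\end{proof}

\subsection{Integrality} Let $W^\sharp$ be $W'$ or $W''$. The space $W^\sharp\oplus(-W')$ is split, of signature $(M,M)$ with $M=N$ or $N+1$. For a vector $\Phi_2$ attached to $-W'$, we have
\begin{equation}\label{double}
\theta_{\Phi\otimes\Phi_2}((g,1),h)=\theta_\Phi(g,h)\,\theta_{\Phi_2}(1,h).
\end{equation}
Take $\Phi_{2,\infty}$ to be the vacuum. Given finitely many $h\in H(\Ab_f)$, we can make the last factor non-zero by changing $\Phi_2$ at any one finite place. Indeed, the Heisenberg translates at that place evaluate a non-zero theta function on a dense set. If $\Phi_\infty$ is holomorphic, then $\theta_{\Phi\otimes\Phi_2}(\cdot,h)$ is a holomorphic form on $\U(M,M)$. Its components have $q$-expansions
\begin{equation}\label{qexp}
\sum_{X\in W^M}\widetilde\Phi(h^{-1}X)\,\mathsf{P}(X)\,q^{(X,X)} .
\end{equation}
Here $\mathsf{P}$ is a polynomial, and $\widetilde\Phi$ is the finite part of $\Phi\otimes\Phi_2$ in the Schr\"odinger model.

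\begin{lemma}\label{integral}
Fix $h\in H(\Ab_f)$ and a pure tensor $\Phi$ which is holomorphic at infinity and standard at $p$. Replace finitely many components of $\Phi$, at split primes outside a fixed finite set, by arbitrary $\Ob$-valued functions. Then $p^C\theta_\Phi(\cdot,h)$ is an integral form if $W^\sharp=W''$, and has integral value at $1$ if $W^\sharp=W'$. The constant is independent of the replacements.
\end{lemma}
\begin{proof}
Choose $\Phi_2$ standard at $p$. At a good prime $\ell\ne p$, the change of model is an integral change of basis followed by a partial Fourier transform. It therefore preserves $\Ob$-valued functions. So the expansions \eqref{qexp} have uniformly bounded denominators, and the same holds after translation by a fixed compact set meeting all connected components. The $q$-expansion principle \cite{La13} bounds the denominators of the form. Finally, \eqref{double} is its pullback under the map which takes the product with a fixed CM abelian variety, and this map extends to integral models.
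\end{proof}

\subsection{Removing ramification} The same expansions give congruences at primes other than $p$.

\begin{proposition}\label{switch}
Let $\pi_0$ be a positive twist of $\pi$ which is unramified at an odd split prime $\ell$. Let $\omega$ be a character of $\FF_\ell^\times$, and put $\psi=\omega\circ\nu_\ell$. If the lift of $\pi_0\psi$ to $H'$ is non-zero, then so is the lift of $\pi_0\eta^j$ for some $j\ge0$.
\end{proposition}
\begin{proof}
By \eqref{GJ}, the spherical vector and $\Phi_\ell=\psi(\det X)\mathbf 1_{\GL_N(\ZZ_\ell)}$ have a non-zero local lift, which is an eigenvector for $\GL_N(\ZZ_\ell)$. By Howe duality and weak approximation, we can complete them to global data with $\theta(f\psi,\Phi)(1)\ne0$.

The integral over $[H]$ is a sum over finitely many $h_i\in H(\Ab_f^\ell)$ of integrals over $H(\RR)$. Choose $\Phi_2$ standard at $\ell$, with all $\theta_{\Phi_2}(1,h_i)\neq0$. Absorb the archimedean integrals and the constants $\theta_{\Phi_2}(1,h_i)^{-1}$ into polynomials $\mathsf{P}_i$. For a character $\kappa$ of $\ZZ_\ell^\times$, extended by zero, put
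\[
\mathcal F_\kappa=\sum_i\sum_{X\in W^N}\kappa\big(\det(X)^e\,\nu_\ell(\det h_i)\big)\,\widetilde\Phi(h_i^{-1}X)\,\mathsf{P}_i(X)\,q^{(X,X)} .
\]
Here $\widetilde\Phi$ is taken standard at $\ell$, and the coefficients are read $\ell$-adically through $\iota_\ell$. For $\kappa=\omega$ or $\kappa(x)=x^j$ with $j\ge0$, this is a component of a classical theta series of level $\Gamma_1(\ell)$. It therefore defines a function on the $\ell$-adic Igusa tower of $\U(N,N)$.

The subgroup $\U(W')\times\U(-W')$ defines a CM point, which is ordinary because $\ell$ splits. Lift it to the Igusa tower by a trivialisation compatible with a basis of $W'$. This identifies the two factors at $\ell$ with the two factors of the Siegel Levi $\GL_N(E\otimes\QQ_\ell)$. The factor $\U(W')$ acts on the part of the Hodge bundle carrying the weight of $\mathsf{P}_i$, hence on the component of $X$ selected by $\iota_\ell$. So the vector at $\ell$ is $\kappa(\det X)^e\mathbf 1_{\GL_N(\ZZ_\ell)}\otimes\Phi_{2,\ell}$. By \eqref{double}, and up to non-zero CM periods, the value of $\mathcal F_\kappa$ at this point is $\theta(f\psi,\Phi)(1)$ if $\kappa=\omega$. It is a value of a theta lift of $f\eta^j$ if $\kappa=x^j$.

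Choose a sequence of $j\geq 0$ such that $x^j\to\omega(x)$ uniformly on $\ZZ_\ell^\times$. The $q$-expansions converge uniformly, as do their translates by the Siegel Levi to the other components. By the $\ell$-adic $q$-expansion principle \cite[Ch.~8]{Hi}, the values at our point converge. Their limit is non-zero.
\end{proof}

\subsection{The tame family}\label{s:family} Fix pure tensors $f$ and $\Phi$, unramified at $p$, such that $\Theta=\theta(f,\Phi)$ is a non-zero element of $M_n$. The Jacquet module of $\Theta_p$ contains $|\cdot|^{-1/2}$, so $U$ has the eigenvalue $1$ on $\Theta_p^J$. This space is spanned by the images of the spherical vector under powers of $U$. Hence $\eo\Theta\ne0$.

The restriction of $\tau$ to $\U(N)$ contains the type $(\lambda_2+n,\dots,\lambda_N+n,n)$. Since $G(\QQ)$ is dense in $G(\RR)\times G(\QQ_p)$, there is $g_0\in g_pG(\Ab_f^p)$ such that the form $h'\mapsto\eo\Theta(h'g_0)$ on $H'$ has a non-zero component of this type. Fix an automorphic representation $\sigma'$ of $H'$ to which this component has non-zero projection, and put $V'=\rho_{\sigma'}$. The infinitesimal character $(a_i')$ of $\sigma'$ satisfies
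\begin{equation}\label{weights}
a_i'>0,\qquad \sum a_i'<\sum a_i .
\end{equation}

Let $K_0$ be a neat level for $\Theta$. We enlarge $S$ to contain $v_0$ and every prime at which any of our fixed choices is not standard. Let $Q$ be a finite set of split primes $\ell\notin S$ with $\ell\equiv1\pmod{p^m}$. Fix surjections $\log_\ell\colon\ZZ_\ell^\times\to\ZZ/p^m$, and put
\[
R_Q=\Ob[x_\ell:\ell\in Q]/\big((1+x_\ell)^{p^m}-1\big),\qquad \Psi=\prod_{\ell\in Q}(1+x_\ell)^{\log_\ell\circ\,\nu_\ell}.
\]
For $\ell\in Q$, replace $\Phi_\ell$ by the function
\[
\Psi(\det X_0)\,\mathbf 1_{\GL_N(\ZZ_\ell)}(X_0)\,\mathbf 1_{M_{N\times2}(\ZZ_\ell)}(X_1),
\]
where the block $X_0$ corresponds to $W'$. Let $\Theta_Q$ be the resulting lift of $f\Psi$. It is invariant under the group $K_1(\ell)$ of elements of a parahoric subgroup of type $(N,2)$ whose $N\times N$ block has determinant $1$ modulo $\ell$.

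\begin{proposition}\label{family}
There are elements $\vartheta_Q\in p^{-C}R_Q$ such that the following hold.
\begin{enumerate}
\item $\Theta_Q\in p^{-C}M_n\otimes R_Q$. At split primes outside $S\cup Q$, it has the Hecke eigenvalues of $V\Psi\oplus1\oplus\epsilon$.
\item $\Theta_Q(0)=\prod_{\ell\in Q}\mathcal P_\ell\cdot\Theta$. Here $\mathcal P_\ell$ is the spherical Hecke operator of $H'(\QQ_\ell)$ acting on $\sigma$ by $\det(1-\Fr_v^{-1}\mid\rho_\sigma)$, for one of the primes $v\mid\ell$.
\item $\vartheta_Q|_{x_\ell=0}=\det(1-\Fr_v^{-1}\mid V\Psi)\cdot\vartheta_{Q-\{\ell\}}$.
\item If $\vartheta_Q\ne0$, then the lift of $\pi\psi$ to $H'$ is non-zero for some complex specialisation $\psi$ of $\Psi$. If the lift of $\pi$ to $H'$ is non-zero, then $\vartheta_\varnothing\ne0$.
\item There is a Laurent polynomial $q_0$ in the values of $\Psi$ on uniformisers at the split primes of $S$, independent of $Q$ and with $q_0(1)=1$, such that
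\[
q_0\prod_{\ell\in Q}\big((1+x_\ell)^e-1\big)\cdot(\Theta_Q)_P(g_iu)\in p^{-C}\vartheta_QR_Q\otimes\tau
\]
for all $g_iu$ as in Lemma \ref{lift}.
\end{enumerate}
\end{proposition}
\begin{proof}
The integrand is invariant under $H(\ZZ_\ell)$ for $\ell\in Q$. So $\Theta_Q$ is a sum over a class set which does not depend on $Q$. Part (1) now follows from Lemma \ref{integral} and Proposition \ref{thetafacts}. Part (2) is Tamagawa's identity $\mathbf 1_{\GL_N(\ZZ_\ell)}=\mathcal P_\ell\,\mathbf 1_{M_N(\ZZ_\ell)}$.

Consider data $(f',\Phi')$ for the lift to $H'$ which are unramified outside $S\cup Q$, with $f'_\ell$ spherical and $\Phi'_\ell=\Psi(\det X)\mathbf 1_{\GL_N(\ZZ_\ell)}$ for $\ell\in Q$. Put $\mathcal L(f',\Phi')=\theta(f'\Psi,\Phi')(1)$. If the local lifts to $H'$ do not form a non-zero automorphic representation $\pi'$, then $\mathcal L=0$ and we put $\vartheta_Q=0$.

Otherwise $\pi'$ has multiplicity one. So, at each specialisation $\psi$, the functional $\mathcal L$ is a scalar multiple of the following one: apply the local lifts at $S\cup\{\infty\}$, and evaluate the resulting form in $\pi'$ at $1$. The local lifts at infinity and at non-split places do not depend on $\psi$. At split $v\in S$, they are given by \eqref{GJ}. They are thus rational functions of the value of $\psi_v$ on a uniformiser, regular on the unit circle by temperedness.

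Fix data $(f^0,\Phi^0)$, unramified at $p$, on which this second functional is non-zero at $\psi=1$. This choice is made before $S$ is enlarged. Put $\vartheta_Q=\mathcal L(f^0,\Phi^0)$. Lemma \ref{integral} bounds its denominators, and (3) and (4) follow. Moreover, for any finite set of data at $S\cup\{\infty\}$, there is $q_0$ as in (5) with $q_0\mathcal L(f',\Phi')\in p^{-C}\vartheta_QR_Q$.

The constant terms in (5) involve only finitely many data at $S\cup\{\infty\}$. At $\ell\in Q$, they involve an $R_Q$-valued function on $M_N(\FF_\ell)$ which transforms on the left by $\Psi\circ\det$. The stabiliser of a singular matrix contains elements of every determinant. So, after multiplication by $(1+x_\ell)^e-1$, this function is a multiple of $\Phi'_\ell$. This proves (5).
\end{proof}

\section{Congruences with cusp forms}\label{s:cong}

\subsection{Monodromy} For $v\in S-\{p,v_0\}$, let $d_v$ be the rank of the monodromy operator of $\phi_{\pi_v}$.

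\begin{lemma}\label{mono}
There is an element $t_v$ of the Hecke algebra of level $K_{0,v}$ which fixes $\Theta$ and kills every irreducible representation whose parameter has monodromy of rank $>d_v$.
\end{lemma}
\begin{proof}
Every such representation with $K_{0,v}$-fixed vectors is a subquotient of some $\operatorname{Ind}(\delta\otimes\xi)$, where $\xi$ is an unramified character. Here $\delta$ runs over finitely many discrete series of Levi subgroups, each giving monodromy of rank $>d_v$. We claim that $\Theta_v$ is not a subquotient of any of these.

Suppose that it is, and let $\phi'$ be the parameter of $\delta\otimes\xi$. The local correspondence is compatible with cuspidal support \cite{Moe,KMSW}. So $\phi'$ has the same restriction to the Weil group as the tempered Weil--Deligne representation $\phi_{\pi_v}\oplus\mathrm{St}_2$, whose monodromy has rank $d_v+1$. On each cuspidal line, the number of segments is at least the largest multiplicity of a point. Equality holds for a tempered parameter, and on the line through $|\cdot|^{1/2}$ the largest multiplicity is that of $|\cdot|^{1/2}$.

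The Jacquet module of $\Theta_v$ has $|\cdot|^{-1/2}$ as a first exponent. By the geometric lemma and Casselman's criterion, some segment of $\phi'$ has upper end $|\cdot|^{-1/2}$. This segment does not contain $|\cdot|^{1/2}$, so $\phi'$ has more segments on this line than the tempered parameter. Its monodromy therefore has rank at most $d_v$, a contradiction.

The Hecke algebra modulo the annihilator of these induced families embeds in a finite sum of their universal unramified twists. These are finite over the Bernstein centre. By the Artin--Rees lemma, each simple module of this quotient is a subquotient of a fibre. Hence the annihilator acts non-trivially on the simple module $\Theta_v^{K_{0,v}}$. Being a two-sided ideal, it contains an element acting as the identity.
\end{proof}

We put $t=\prod t_v$.

\subsection{Ribet's method} Let $x=(x_\ell)$ with $x_\ell\in p\Ob$. Evaluation at $x$ gives a map $R_Q\to\Ob/p^m$, and we write $\psi_x$ for the image of $\Psi$. We write $\Theta_Q(x)$ and $\vartheta_Q(x)$ for the values of any polynomial lifts. For $j\le m$, put
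\[
\Sel_Q(x,j)=\ker\big(\HH^1(G_{S\cup Q},T\psi_x/p^j)\to\HH^1(I_\pp,T\psi_x/p^j)\big).
\]

\begin{proposition}\label{ribet}
Assume \textup{(Im)}, and fix $c>0$. Suppose that
\begin{itemize}
\item $|x_\ell|\ge|p|^c$ for all $\ell\in Q$, and $q_0(\psi_x)$ is a unit;
\item $\|\eo t\,\Theta_Q(x)\|\ge|p|^c$;
\item $p^c$ kills $\Sel_Q(x,j)$ for all $j\le m$.
\end{itemize}
Then $\min(m,v_p(\vartheta_Q(x)))$ is bounded in terms of $c$ and $\#Q$.
\end{proposition}
\begin{proof}
In this proof the constants $C$ may depend on $c$. Let $j$ be an integer within $C$ of this minimum, which we allow ourselves to decrease by constants. We must bound $j$.

\medskip\noindent\emph{Step 1. The Hecke algebra.} By Proposition \ref{family}(5) and Lemma \ref{lift}, there is a cusp form $F$ of weight $n+w$ congruent to $\mathrm{Ha}^{w/(p-1)}p^C\Theta_Q(x)$ modulo $p^j$. Here $w$ is large and divisible by $(p-1)p^j$. The form $\eo tF$ has norm at least $|p|^C$, and it is an eigenform modulo $p^{j-C}$.

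Let $\TT$ be the algebra generated by the Hecke operators at split primes outside $S\cup Q$, acting on the representations $\sigma$ which occur in $\eo tF$. We take coefficients in a large finite extension $\OO'$ of $\OO$. After decreasing $j$, we obtain a homomorphism $\TT\to\OO'/p^j$ giving the eigenvalues of $V\psi_x\oplus1\oplus\epsilon$. Let $I$ be its kernel. Localise $\TT$ at the maximal ideal $\mathfrak m\supset I$, and retain only the $\sigma$ which survive.

Each $\sigma_\infty$ is a holomorphic discrete series with infinitesimal character $(a_1,\dots,a_N,-\frac12,\frac12-w)$. So the weights of $\rho_\sigma$ at $\pp$ are $\frac12-a_i$, $1$ and $w$. A unit eigenvalue of $U$ gives a crystalline Frobenius eigenvalue of valuation $-w$ at one prime above $p$. The slopes at $\pb$ are at least $-\frac12-a_1$, so this prime is $\pp$. By weak admissibility and duality:
\begin{equation}\label{line}
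\text{$I_\pp$ acts on a line in $\rho_\sigma$ by $\epsilon^w$, and $I_{\pb}$ acts on a quotient by $\epsilon^{1-w}$.}
\end{equation}

The reduction $\bar\rho_\sigma$ has the three distinct irreducible constituents $1$, $\bar\epsilon$ and $\bar V$. If some $b_i>1$ in Theorem \ref{gal}, then $\rho_\sigma$ must have a summand $\xi\oplus\xi\epsilon$ with $\bar\xi=1$. We call such $\sigma$ \emph{degenerate}. The weight of $\xi$ at $\pp$ is not $w$, since $w+1$ is not a weight.

For each prime $v$ of $E$ above $(S\cup Q)-\{p,v_0\}$, we choose $i_v\in I_v$ as follows. Above $S$, take a fixed element with non-trivial image in $\ZZ_p(1)$ which is unipotent in $V$ and in all parameters of level $K_{0,v}$. Above $Q$, take a tame generator and put $d_v=N$. For non-degenerate $\sigma$, we have
\begin{equation}\label{rank}
\operatorname{rank}(\rho_\sigma(i_v)-1)\le d_v .
\end{equation}
Above $S$, this is Lemma \ref{mono}. Above $Q$, the parahoric subgroup acts on some vector of $\sigma_\ell$ by a character of the determinant of the $N\times N$ block. If the character is non-trivial, the Jacquet module shows that the parameter has an unramified summand of dimension two. If it is trivial, then $\sigma_\ell$ is Iwahori-spherical but not a twist of Steinberg, so its monodromy has at least two Jordan blocks.

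\medskip\noindent\emph{Step 2. Extensions.} Number the residual constituents $1,\bar\epsilon,\bar V$ as $1,2,3$. By \cite[Theorem 1.4.4 and Proposition 1.5.1]{BC09}, we can write $\rho=\prod\rho_\sigma$ in blocks $(a_{kl})$ with the following properties. The entries of $a_{kl}$ generate fractional ideals $A_{kl}\subset\TT[1/p]$. We have $A_{kk}=\TT$ and $A_{kl}A_{lk'}\subset A_{kk'}$, and $A_{kl}A_{lk}\subset I$ for $k\ne l$. The diagonal blocks modulo $I$ are $1$, $\epsilon$ and $T\psi_x$. Put
\[
B_2=A_{21}/(A_{23}A_{31}+IA_{21}),\qquad B_3=A_{31}/(A_{32}A_{21}+IA_{31}).
\]
By \cite[Theorem 1.5.5]{BC09}, the cocycles $a_{21}$ and $a_{31}$ give injections
\[
\operatorname{Hom}(B_2,\OO'/p^j)\hookrightarrow\HH^1(G_{S\cup Q},\OO'/p^j(1)),\qquad
\operatorname{Hom}(B_3,\OO'/p^j)\hookrightarrow\HH^1(G_{S\cup Q},T\psi_x/p^j).
\]
The same theorem modulo $\mathfrak m$ bounds the dimension of $A_{kl}/(A_{kk'}A_{k'l}+\mathfrak mA_{kl})$, for distinct $k,k',l$, by that of a residual $\operatorname{Ext}^1$. These dimensions are bounded in terms of $\#Q$. By Nakayama's lemma, every $A_{kl}$ has at most $C$ generators.

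\medskip\noindent\emph{Step 3. The primes above $p$.} The $I_\pp$-module $V\oplus\epsilon$ has no trivial subquotient. So some $\beta_0\in\OO[I_\pp]$ of augmentation zero acts on it by a non-zero scalar $b$. Put $\beta=\beta_0-\epsilon^w(\beta_0)$. Write the last $N+1$ rows of $\rho(\beta)$ as $(y\mid Y)$, with $y$ a column. For $g\in I_\pp$, write the same rows of $\rho(g)-\epsilon^w(g)$ as $(y_g\mid Y_g)$. By \eqref{line}, all these rows kill a common non-zero vector in each component. So any $N+2$ of them have determinant zero, which says that
\[
\det(Y)\,y_g=Y_g\operatorname{adj}(Y)\,y .
\]
Here $\det Y\equiv b^{N+1}\pmod I$, and $\operatorname{adj}(Y)y\in A_{21}\oplus A_{31}^N$. Thus $b^{N+1}a_{21}$ and $b^{N+1}a_{31}$, with values in $B_2$ and $B_3^N$, are coboundaries on $I_\pp$. The third hypothesis now shows that $p^CB_3=0$. The transposed argument, using the quotient in \eqref{line}, shows that $p^Ca_{21}$ is also a coboundary on $I_{\pb}$.

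\medskip\noindent\emph{Step 4. The cyclotomic extension.} The matrix of $i_v-1$ on $T\psi_x$ has a minor of size $d_v$ and valuation at most $C$. Border the corresponding minor of $\rho(i_v)-1$ by the row of block $2$ and the column of block $1$. The resulting determinant vanishes. This follows from \eqref{rank} on non-degenerate components, and on degenerate ones the new column is zero. Expanding the determinant gives $p^Ca_{21}(i_v)=0$ in $B_2$.

So $p^C$ times any class coming from $B_2$ is trivial on inertia at every prime except $v_0$. The class group and unit group of $E$ are finite. Hence, after increasing $C$, this class is a multiple of the Kummer class of $v_0$. It is trivial on $I_\pp$ and $\log_pv_0\ne0$, so it is killed by a bounded power of $p$. Therefore $p^CB_2=0$.

\medskip\noindent\emph{Step 5. Conclusion.} Steps 3 and 4 show that $p^C$ kills $(A_{21}\oplus A_{31})\otimes\TT/I$. The number of generators is bounded, so by the Cayley--Hamilton theorem some $z\in p^C+I$ kills $A_{21}\oplus A_{31}$.

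On a component where $z\neq0$, the entry $a_{11}$ is a residually trivial character occurring in $\rho_\sigma$. If its weight at $\pp$ is $w$, then $\sigma$ is non-degenerate, and purity shows that its weight at $\pb$ is $1-w$. Fix $g\in I_\pp$ and $g'\in I_{\pb}$ on which $\epsilon$ has infinite order, and put
\[
z'=\big(a_{11}(g')-\epsilon(g')^{1-w}\big)\big(a_{11}(g)-\epsilon(g)\big)\prod_{i=1}^N\big(a_{11}(g)-\epsilon(g)^{1/2-a_i}\big).
\]
Then $zz'=0$. Modulo $I$, the element $z'$ is a non-zero constant independent of $Q$ and $j$. Hence $p^C\in I$, and $j\le C$.
\end{proof}

\section{Auxiliary primes}\label{s:primes}

Assume (Im), and suppose that $\dim\Sel(V)=2r$. Fix cocycles $c_1,\dots,c_{2r}$ with values in $T$ giving a basis.

\subsection{The choice of Frobenius elements}

\begin{lemma}\label{cheb}
There are $\gamma_0,\dots,\gamma_r\in\ker(\epsilon)\subset G_S$, semisimple on $V$, such that:
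\begin{enumerate}
\item no $\gamma_i$ has the eigenvalue $1$ on $V'$, and $\gamma_0$ does not have it on $V$;
\item for $i\ge1$, the eigenvalue $1$ of $\gamma_i$ on $V$ is simple;
\item the $2r$ linear forms $c\mapsto c(\gamma_i)\in V/(\gamma_i-1)$ and $c\mapsto c^*(\gamma_i)\in V^*(1)/(\gamma_i-1)$, for $i\ge1$, are independent on $\Sel(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak g$ be the Lie algebra of the image of $\ker(\epsilon)$ on $V\oplus V'$. It is reductive. By (Im), it contains a copy $\mathfrak s$ of $\mathfrak{sp}_N(\QQ_p)$ acting on $V$ by the standard representation.

The centre of $\mathfrak g$ acts on $V\oplus V'$ by non-zero characters. Otherwise the determinant of some eigenspace would be a power of $\epsilon$ on an open subgroup of $G_E$. This is impossible, because all weights are $\le0$ above $\pp$ and $\ge1$ above $\pb$. So some central $Z$ is invertible on $V\oplus V'$. Its trace on $V$ lies in $\QQ_p$, since $\det V$ is algebraic and $p$ splits. We may therefore assume that $Z=1$ on $V$. Put $\gamma_0=\exp(p^kZ)$ for large $k$.

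Take a diagonal $Y\in\mathfrak s$ with eigenvalues $\pm1,\pm y_2,\dots,\pm y_n$, where the $y_i$ are generic. Then $Z+Y$ has the simple eigenvalue $0$ on $V$. We claim that it is invertible on $V'$. This is clear if $\mathfrak s$ acts trivially. Otherwise $V'$ is the standard representation of $\mathfrak s$. Comparing determinants, $Z$ then acts on it by $\sum a_i'/\sum a_i$, which is not $\pm1$ by \eqref{weights}. Thus $\gamma=\exp(p^k(Z+Y))$ satisfies (1) and (2).

Let $G_\infty$ be the kernel of $G_S$ on $V\oplus V'\oplus\epsilon$. The element $\gamma_0$ is central in an open subgroup of $G_S/G_\infty$, so this quotient has no cohomology on $V$ or $V^*(1)$. The $c_k$ and the $c_k^*$ therefore remain independent on $G_\infty$. The modules $V$ and $V^*(1)$ are absolutely irreducible and have different weights. Hence the image of $G_\infty\to V^{2r}\oplus V^*(1)^{2r}$ spans the target. Being a subgroup, it is Zariski dense. So we can choose $\gamma_1,\dots,\gamma_r\in G_\infty\gamma$ satisfying (3).
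\end{proof}

For each large $m$, use Chebotarev's theorem to choose distinct split primes $Q=Q_m=\{\ell_0,\dots,\ell_r\}$ outside $S$. We require that a Frobenius element $\Fr_i$ above $\ell_i$ agree with $\gamma_i$ modulo $p^m$ on $T$, on a lattice in $V'$, on $\epsilon$, and on the cocycles $c_k,c_k^*$. We choose $\ell_0$ first. Multiplying a lift of $\gamma_i$ by an inertia element above $\ell_0$ if necessary, we can also arrange that
\begin{equation}\label{move}
v_p\big(\log_{\ell_0}\nu_{\ell_0}(\Fr_i)\big)\le v_p(e)\qquad(1\le i\le r).
\end{equation}
We write $x_i$ for $x_{\ell_i}$.

\begin{lemma}\label{kill}
Fix $c\ge0$, and let $u$ be a sufficiently high power of $p$. Suppose that $|x_i|\le|u|$ for all $i$, and that $|x_i|\ge|p^cu|$ for $i\ge1$. Then $u^2$ kills $\Sel_Q(x,j)$ for all large $m$ and all $j\le m$.
\end{lemma}
\begin{proof}
Suppose not. Since $\bar V$ has no invariants, we obtain a class $y\in\HH^1(G_{S\cup Q},T\psi_x/u^2)$ whose reduction $\bar y\in\HH^1(G_{S\cup Q},T/u)$ generates a free $\Ob/u$-module. The $I_\pp$-invariants of every quotient of $T$ are killed by the scalar $b$ of Step 3 above. So $p^Cy$ is trivial at $\pp$. Here and below, $C$ is independent of $u$.

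Apply global reciprocity to $\bar y\cup c_k^*$. The local terms above $S$ and $\ell_0$ are killed by $p^C$. At the $2r$ primes $v$ above $\ell_1,\dots,\ell_r$, the local term pairs $\bar y(i_v)\in(T/u)^{\Fr_v}$ with $c_k^*(\Fr_v)$. By Lemma \ref{cheb}(2) and (3), we get $p^C\bar y(i_v)=0$. So $p^C\bar y$ is unramified outside $S$ and trivial at $\pp$. The Selmer complex of $T$ has bounded torsion. After increasing $C$, the class $p^C\bar y$ is therefore a linear combination of the $c_k$.

At the same primes $v$, we have $\ell\equiv1\pmod{p^m}$, and the tame relation gives
\[
(\psi_x(\Fr_v)\Fr_v-1)\,y(i_v)\equiv(\psi_x(i_v)-1)\,y(\Fr_v)\pmod{u^2}.
\]
Project to the line of coinvariants of the limiting Frobenius element. The left side becomes divisible by $p^{-C}u^2$, while $|\psi_x(i_v)-1|\ge|p^Cu|$. So $p^C$ kills the projection of $\bar y(\Fr_v)$. By Lemma \ref{cheb}(3), we conclude that $p^C\bar y=0$. This is impossible when $|u|<|p|^C$.
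\end{proof}

\subsection{Passage to the limit} For $\mathsf{I}\subset\{0,\dots,r\}$, take polynomial lifts of the elements $\vartheta_{\{\ell_i:\,i\in \mathsf{I}\}}$, and pass to the coefficientwise limit in $m$. This gives bounded power series $\vartheta_{\mathsf{I}}$ over $\Cb$. We write $\vartheta$ for the series in all the variables. By Proposition \ref{family}(3),
\begin{equation}\label{norm}
\vartheta_{\mathsf{I}}|_{x_i=0}=P_i\cdot\vartheta_{\mathsf{I}-\{i\}},\qquad P_i=\det\big(1-(\Psi(\Fr_i)\gamma_i)^{\pm1}\mid V\big).
\end{equation}
Here $P_0(0)\ne0$, and $P_i(0)=0$ for $i\ge1$. By \eqref{move} and Lemma \ref{cheb}(2), each $P_i$ with $i\ge1$ has a simple zero at the origin along the $x_0$-axis.

\begin{lemma}\label{cone}
Fix $c\geq0$. If $X$ is a sufficiently high power of $p$, then $\vartheta(XY,X,\dots,X)\ne0$ for all $Y\in\Cb$ with $|Y|\le|p|^{-c}$.
\end{lemma}
\begin{proof}
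By Proposition \ref{family}(2), we have $\eo t\Theta_Q(0)=\prod\mathcal P_\ell\cdot\eo\Theta$. Restrict this form to $H'(\Ab)g_0$ and project to $\sigma'$. This operation is a fixed linear combination of evaluations at ordinary CM points, so it is bounded for $\|\cdot\|$. The result is a fixed non-zero vector times $\prod\det(1-\Fr_v^{-1}\mid V')$. By Lemma \ref{cheb}(1), it follows that $\|\eo t\Theta_Q(0)\|\ge|p|^C$ for large $m$. By Proposition \ref{family}(1), the same bound holds at all sufficiently small $x$.

Represent our point by a sequence of $\Ob$-valued points. If $Y\ne0$, then Lemma \ref{kill} shows that Proposition \ref{ribet} applies, with a constant independent of $m$. So the values of $\vartheta_{Q_m}$ do not tend to zero. If $Y=0$, apply the same argument to $Q_m-\{\ell_0\}$ and use \eqref{norm}.
\end{proof}

\begin{proposition}\label{both}
Suppose that $\pi$ is positive, that \textup{(Im)} holds, and that $\dim\Sel(V)$ is even.
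\begin{enumerate}
\item There are a set $Q$ as above and characters $\omega_\ell$ of $\FF_\ell^\times$ such that the lift of $\pi\otimes\prod_{\ell\in Q}\omega_\ell\circ\nu_\ell$ to $H'$ is non-zero.
\item If the lift of $\pi$ to $H'$ is non-zero, then $\Sel(V)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{cone}, some $\vartheta_{Q_m}$ is non-zero. This gives (1).

For (2), suppose that $r\ge1$. We claim that $\vartheta$ vanishes to order at least $r$ at the origin. A monomial involving all of $x_1,\dots,x_r$ has degree at least $r$. Any other monomial occurs in $\vartheta|_{x_i=0}$ for some $i\geq1$, so the claim follows from \eqref{norm} by induction.

On the other hand, $\vartheta_\varnothing\ne0$. By \eqref{norm}, the series $\vartheta(x_0,0,\dots,0)$ therefore has order exactly $r$. Hence
\[
X^{-r}\vartheta(XY,X,\dots,X)=g(Y)+O(X),
\]
where $g$ is a polynomial of degree $r$. Choose a disc $|Y|\le|p|^{-c}$ containing a root of $g$. By Weierstrass preparation, the left side has a zero in this disc for all small $X$. This contradicts Lemma \ref{cone}.
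\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{s:proofB}
Twisting by a power of $\eta$, we may assume that $\pi$ is positive. By Lemma \ref{parity}, Proposition \ref{both} applies to every $\pi\eta^k$ with $k\ge0$. Start from Proposition \ref{both}(1), and apply Proposition \ref{switch} to the primes of $Q$ one at a time. We find $k\ge0$ such that the lift of $\pi\eta^k$ to $H'$ is non-zero. By Proposition \ref{both}(2), its Selmer group vanishes. By Lemma \ref{parity}, localisation at $\pp$ is then injective for all but finitely many $\kappa$. The same argument for $\pi^\vee$, whose Galois representation is $V^c$, treats $\pb$.

For all but finitely many $\kappa$, the local groups have dimension $N$. The global Euler characteristic formula gives $\dim\HH^1-\dim\HH^2=N$. So both localisation maps are isomorphisms, and $\HH^2=0$. The last assertion follows because the local Bloch--Kato subspaces have dimensions $h$ and $N-h$. \qed

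\section{Local conditions in a ramified tower}\label{s:local}

This section is independent of the preceding ones. We use the notation of Theorem \ref{C}, and put $N=\dim V$ and $D=\mathbf D_{\mathrm{cris}}(V)$. Fix $L\subset\CC_p$, and let $\breve L$ be the completed maximal unramified extension of $L$. The Hodge--Tate decomposition gives a surjection
\[
\mathrm{pr}\colon V\otimes_L\CC_p\longrightarrow\bigoplus\nolimits_{i\ge0}\operatorname{gr}^iD\otimes_L\CC_p .
\]
Its kernel $V_+$ is the sum of the parts of positive weight, and has dimension $h$.

\subsection{Irrationality of the Hodge--Tate filtration}

\begin{lemma}\label{irr}
Let $\breve L\subset\mathcal K\subset\Cb$ be a field with $|\mathcal K^\times|=|L^\times|$. Then no non-zero $\mathcal K$-linear form on $\bigwedge^hV\otimes_L\mathcal K$ vanishes on $\bigwedge^hV_+$.
\end{lemma}
\begin{proof}
The $\breve L$-linear forms vanishing on $\bigwedge^hV_+$ make up a proper subspace stable under the inertia group of $L$. This subspace is zero by irreducibility. So the Pl\"ucker coordinates of $V_+$ are linearly independent over $\breve L$. Their $\breve L$-span has an orthogonal basis, because $\breve L$ is complete and discretely valued. The fields $\breve L$ and $\CC_p$ have the same residue field, so the members of this basis have absolute values in distinct cosets of $|L^\times|$. They therefore remain independent over $\mathcal K$.
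\end{proof}

\subsection{Iwasawa classes} Let $\varepsilon=(\zeta_{p^r})$, and put $X=[\varepsilon]-1\in\Ainf$ and $t=\log[\varepsilon]$. Let $\theta\colon\Ainf\to\OO_{\CC_p}$ be Fontaine's map. For $a\in\ZZ_p^\times$, let $\sigma_a$ be the corresponding element of $\operatorname{Gal}(\QQ_p(\mu_{p^\infty})/\QQ_p)$. Put $\mathcal A=\Ainf\otimes_{\ZZ_p}T$.

Take the Wach module of a Tate twist of $T$ with non-negative weights, and undo the twist \cite{Be04}. This gives a free $\OO[[X]]$-module $\mathcal N$ of rank $N$ inside the $(\varphi,\Gamma)$-module of $T$. It is stable under the $\sigma_a$ and under the left inverse $\psi$ of $\varphi$. For some $b\geq0$, it satisfies
\begin{equation}\label{wach}
X^b\mathcal A\subset\Ainf\otimes\mathcal N\subset X^{-b}\mathcal A,\qquad \mathcal N\subset t^{-b}\mathbf B^+_{\mathrm{rig},\QQ_p}\otimes D .
\end{equation}
Let $e_1,\dots,e_N$ be a basis of $X^{b+1}\mathcal N$, and put $x_k=[\varepsilon]\varphi^{j_0}(e_k)$. The integer $j_0\geq1$ will be chosen below.

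Write the tautological character $G_{\QQ_p}\to\Lambda^\times$ as the product of an unramified character and a character factoring through $\epsilon$. Let $\varpi\in(W(\overline{\FF}_p)\widehat\otimes\Lambda)^\times$ be a period of the unramified factor. The series $\sum_{i\ge0}\varphi^i(x_k\varpi)$ converges, since $x_k\in X\mathcal A$. Its sum is fixed by $\psi$, since $\psi(x_k)=0$. By Fontaine's description of Iwasawa cohomology \cite{CC}, it defines a class $z_k\in\HH^1(\QQ_p,T\otimes\Lambda)$.

Let $x$ be one of the $x_k$. For $j\ge j_0$, write
\[
x=\sum_c[\varepsilon]^c\varphi^j(x_{c,j}),\qquad S_j(x)=\sum_c[\varepsilon]^{\log c}\,\varphi^j\sigma_{1/c}(x_{c,j}).
\]
Here $c$ runs over the integers in $[0,p^j)$ congruent to $1$ modulo $p^{j_0}$, and $x_{c,j}\in\mathcal N$. For $c'=c+p^ji$, we have $\log c'\equiv\log c+p^ji/c\pmod{p^{2j}}$. Substitute $x_{c,j}=\sum_{i=0}^{p-1}[\varepsilon]^i\varphi(x_{c',j+1})$ into $S_j(x)$. We see that $S_{j+1}(x)-S_j(x)$ is an $\Ainf$-linear combination of terms
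\[
\varphi^{j+1}\big(([\varepsilon]^{a}\sigma_{1/c'}-\sigma_{1/c})\,x_{c',j+1}\big),\qquad a\in p^{j-1}\ZZ_p .
\]
The operators in parentheses tend to zero uniformly on the compact module $\mathcal N$. So there are integers $M_j\to\infty$, independent of $j_0$, such that
\begin{equation}\label{diff}
S_{j+1}(x)-S_j(x)=p^{M_j}\alpha_j+\beta_j,\qquad\alpha_j\in\varphi^{j+1}(X)^{-b}\mathcal A,\quad\beta_j\in\varphi^{j+1}(X)^{M_j}\mathcal A .
\end{equation}
Choose $j_0$ so that $M_j\ge2b+2$ for $j\ge j_0$. The series $\beta=\sum\beta_j$ converges weakly in $\mathcal A$, and we put
\[
\widehat x=S_{j_0}(x)+\beta+\sum\nolimits_j p^{M_j}\alpha_j\in W(\CC_p^\flat)\otimes_{\ZZ_p}T .
\]
Modulo $p$, we have $\varphi^{-j_0}(\widehat x_k)\in e_k+X^{2b+2}\mathcal A$. By \eqref{wach}, the $\widehat x_k$ form a basis over $W(\CC_p^\flat)\otimes\OO$.

\subsection{The dual exponential} Let $\chi$ have conductor $p^r$, with $r$ large. Choose a generator $\gamma$ of $\Gamma$ such that the inertia element with cyclotomic character $\exp(p)$ maps to $\gamma^{p^s}$. Define $y\in\ZZ_p^\times$ by
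\begin{equation}\label{y}
\chi(\gamma)=\zeta_{p^{r+s-1}}^{-y}.
\end{equation}
Viewing the restriction of $\chi$ to inertia as a character of $\ZZ_p^\times$, we have $\chi(c)=\zeta_{p^r}^{-y\log c}$ for $c\equiv1\pmod p$.

\begin{lemma}\label{exp}
There is an injective linear map $\mathrm{n}_\chi\colon\Fil^0\mathbf D_{\mathrm{dR}}(V\chi)\otimes_{L(\chi)}\CC_p\to\bigoplus_{i\ge0}\operatorname{gr}^iD\otimes_L\CC_p$ such that, for all $k$,
\[
\mathrm{n}_\chi\exp^*(z_{k,\chi})=\mathrm{pr}\big(\sigma_y\theta\varphi^{-r}S_{r-1}(x_k)\big)+O(p^r).
\]
\end{lemma}
\begin{proof}
By the reciprocity law of Cherbonnier--Colmez \cite[Th\'eor\`eme IV.2.1]{CC} (see also \cite[Theorem II.6]{Be03}), the dual exponential at level $r$ of a $\psi$-invariant element is $p^{-r}$ times the coefficient of $t^0$ in its image under $\varphi^{-r}$. We apply $\sum_a\chi(a)\sigma_a$ to this. The terms $\varphi^i(x\varpi)$ with $i\geq1$ contribute coefficients in $\QQ_p(\zeta_{p^{r-1}})$, which are killed.

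Write $\varphi^{-1}(x_{c,r-1})=\sum_it^{-i}w_{c,i}$. By \eqref{wach}, we have $w_{c,i}\in\QQ_p(\zeta_p)\otimes\Fil^iD$, and these elements are bounded independently of $c$ and $r$. Since $\varphi^{-r}[\varepsilon]=\zeta_{p^r}\exp(t/p^r)$, the coefficient of $t^0$ in $\varphi^{-r}(x)$ is
\[
\sum_c\zeta_{p^r}^c\sum_{i\ge0}\frac{c^i}{i!\,p^{ri}}\,w_{c,i}.
\]
In the Gauss sum $G(\chi)=\sum_a\chi(a)\zeta_{p^r}^a$, the terms in a residue class modulo $p$ cancel unless $a\equiv y$. To see this, replace $a$ by $a(1+p^{r-1})$. Hence
\[
\sum_a\chi(a)\,\zeta_{p^r}^{ac}\,\sigma_a(w_{c,i})=G(\chi)\,\zeta_{p^r}^{y\log c}\,\sigma_y(w_{c,i}).
\]
So, up to a non-zero factor independent of $k$, the dual exponential is
\[
\sum_{i\ge0}\frac{v_i}{i!\,p^{ri}},\qquad v_i=\sum_c\zeta_{p^r}^{y\log c}\,c^i\sigma_y(w_{c,i})\in\Fil^iD\otimes_L\CC_p .
\]
The $v_i$ are bounded. Modulo $\Fil^{i+1}$, the element $y^{-i}v_i$ is the $i$-th component of $\mathrm{pr}(\sigma_y\theta\varphi^{-r}S_{r-1}(x))$. Fix a splitting of the filtration, and let $\mathrm n_\chi$ multiply the $i$-th piece by $i!\,p^{ri}y^{-i}$. The terms $v_{i'}$ with $i'<i$ then contribute $O(p^r)$ to that piece.
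\end{proof}

\subsection{Proof of Theorem \ref{C}}
Suppose that the conclusion fails for a sequence of distinct characters $\chi_m$. Let $r_m$ and $y_m$ be as above, and let $g_m$ be an inertia element with $\epsilon(g_m)=y_m$. Consider
\[
\jmath\colon\Ainf\to\Cb,\qquad z\mapsto\big(g_m\theta\varphi^{-r_m}(z)\big)_m .
\]
For $0\neq z_0\in\OO_{\CC_p}^\flat$, we have $|\theta\varphi^{-r}[z_0]|\to1$. By Teichm\"uller expansions, $\jmath$ is an isometry for the $p$-adic norm. It therefore extends to $W(\CC_p^\flat)$, and it maps $W(\overline{\FF}_p)$ onto itself. The field $\mathcal K$ generated by $L$ and the image of $\jmath$ satisfies the hypotheses of Lemma \ref{irr}. The sequence $(\chi_m)$ embeds $\Lambda$ in $\Cb$. By \eqref{y}, this embedding is the composite of $\jmath$ with $\gamma\mapsto[\varepsilon]^{-p^{1-s}}$, so it lands in $\mathcal K$.

In \eqref{diff}, we have $\theta\varphi^{-r}(\beta_j)=0$ for $j\ge r-1$. For $j\le r-2$, the element $\theta\varphi^{-r}(\alpha_j)$ has norm at most $|\zeta_p-1|^{-b}$. It follows that
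\[
\lim_m\sigma_{y_m}\theta\varphi^{-r_m}S_{r_m-1}(x_k)=(\jmath\otimes g)(\widehat x_k),
\]
where $g$ is the limit of the $g_m$ in $\GL(T)$. These vectors define an isomorphism $B\colon\mathcal K^N\to V\otimes_L\mathcal K$. By Lemma \ref{exp}, the maps
\[
\CC_p^N\ni(\mu_k)\longmapsto\mathrm n_{\chi_m}\exp^*\Big(\sum\mu_kz_{k,\chi_m}\Big)
\]
converge to the surjection $\mathrm{pr}\circ B$. Their kernels therefore converge to $B^{-1}(V_+\otimes\Cb)$.

A non-trivial $\Lambda$-linear relation among the $z_k$ would give a non-zero vector of $V\otimes_L\mathcal K$ lying in $V_+\otimes\Cb$. Since $h<N$, wedging with this vector would contradict Lemma \ref{irr}. So the $z_k$ form a basis over $\operatorname{Frac}\Lambda$, and they specialise to a basis for almost all $\chi$. For ramified $\chi$, the kernel of $\exp^*$ is $\HH^1_g=\HH^1_f$. Write $\Omega$ in the basis $z_k$ and pass to the limit. We obtain a non-zero $\mathcal K$-linear form which vanishes on $\bigwedge^hB^{-1}(V_+\otimes\Cb)$. This contradicts Lemma \ref{irr}. \qed

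\section{The anticyclotomic rank formula}

\begin{proof}[Proof of Theorem \ref{A}]
Conditions (Par) and (Mon) are symmetric in the two primes above $p$, so we may compute $h$ at $\pp$. If $h=0$ or $h=N$, the result is contained in Theorem \ref{B}. Assume that $0<h<N$.

The pairing $A$ of \S\ref{s:sel} is the specialisation of a $\Lambda$-bilinear form on $\HH^1(G_S,T\otimes\Lambda)$. This form is alternating, because global classes are isotropic. It is non-degenerate over $\operatorname{Frac}\Lambda$, by local duality and Theorem \ref{B} at both primes. By Theorem \ref{B} again, we may transport it to $\HH^1(E_\pp,T\otimes\Lambda)\otimes\operatorname{Frac}\Lambda$.

Let $\chi$ avoid a suitable finite set, and put $\mathcal H=\HH^1_f(E_\pp,V\chi)$. A global class $a$ lies in $\HH^1_f(E,V\chi)$ if and only if $a_\pp\in\mathcal H$ and $a^*_\pp\in\HH^1_f(E_\pp,(V\chi)^*(1))$. The latter group is the annihilator of $\mathcal H$. Therefore
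\[
\HH^1_f(E,V\chi)\cong\operatorname{rad}(A|_{\mathcal H}).
\]
If $h$ is even, let $\Omega=A^{\wedge h/2}$. If $h$ is odd, let $\Omega=A^{\wedge(h-1)/2}\wedge\xi$, where the linear form $\xi$ is chosen so that $\Omega\neq0$. In both cases we clear denominators. By (Mon), Theorem \ref{C} applies. It shows that $A|_{\mathcal H}$ has rank $2\lfloor h/2\rfloor$ for all but finitely many $\chi$. Since $\dim\mathcal H=h$, the radical has dimension $0$ if $h$ is even and $1$ if $h$ is odd.
\end{proof}

The corollary in the introduction follows from Shapiro's lemma.

\end{document}
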